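\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Wave equations with general derivative nonlinearities]{Inverse problems for wave equations with general derivative nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $\square_gu+F(x,u,du)=f$ on a globally hyperbolic manifold of dimension at least three, with both $g$ and the smooth function $F$ unknown. Suppose that the equation cannot be made linear near any point by a change of the unknown. We show that the source-to-solution map near a time-like curve determines the equation in the causal diamond, for small $(u,du)$, up to conformal diffeomorphisms and changes of the unknown. Null forms are allowed. The hypothesis cannot be dropped: for the linear wave equation, a flat diamond and one that is not conformally flat can have the same source-to-solution map.
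\end{abstract}

\maketitle

\section{Introduction}
Let $(M,g)$ be a globally hyperbolic Lorentzian manifold of dimension $n\ge3$ and signature $(-,+,\dots,+)$, and let $\square_g=\Div\nabla_g$. We identify vectors with covectors using $g$ and write $\ip{\cdot}{\cdot}$ for the inner product. Consider
\begin{equation}\label{eqP}
Pu=\square_gu+F(x,u,du),\qquad F(x,0,0)=0,
\end{equation}
where $F(x,z,p)$ is a smooth real function of the $1$-jet $(x,z,p)$, $z\in\R$, $p\in T_x^*M$. Our main example is the quadratic derivative nonlinearity
\begin{equation}\label{eqw}
F(x,u,du)=w(x,u)(du,du),
\end{equation}
with $w(x,u)$ a symmetric bilinear form on $T^*_xM$. Such a form is called null if it vanishes on light-like covectors, or equivalently if it is a multiple of $g^{-1}$.

We write $I^\pm$ and $J^\pm$ for chronological and causal futures and pasts, and $I(x,y)=I^+(x)\cap I^-(y)$. By \cite{BS}, $M$ is a product whose slices $\{t=\mathrm{const}\}$ are Cauchy hypersurfaces. Let $\mu:[-1,1]\to M$ be a smooth future-pointing time-like curve. Let $V$ be a connected, relatively compact open neighborhood of $\mu$ with $\overline V\subset M(T_0)=\{t<T_0\}$. For small $f\in C_0^\infty(V)$ we solve
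\begin{equation}\label{eqsource}
Pu=f\ \text{ in }M(T_0),\qquad u=0\ \text{ outside }J^+(\supp f),
\end{equation}
and define the source-to-solution map by $L(f)=u|_V$. The problem is to recover $g$ and $F$ from $L$ in the causal diamond $D=I(\mu(-1),\mu(1))$.

Kurylev--Lassas--Uhlmann \cite{KLU} recovered the conformal class of $g$ for $F=a(x)u^2$ by making waves interact. Lassas--Uhlmann--Wang \cite{LUW} and Feizmohammadi--Lassas--Oksanen \cite{FLO} treated further nonlinearities. For \eqref{eqw} and $n=4$, Wang--Zhou \cite{WZ} recovered the conformal class under the assumption
\begin{equation}\label{condA}
w=\mathcal N_0+u\mathcal N_1+u^2\cM+O(u^3),\quad \mathcal N_0,\mathcal N_1\text{ null},\quad \cM\text{ not null}.\tag{A}
\end{equation}
They obtained an isometry if $\cM$ is known and constant or if the metrics are Ricci flat. Uhlmann--Zhang \cite{UZ} proved the analogue for boundary data. For a known metric and null $\mathcal N_0$, they also recovered $\mathcal N_1$ and $\cM$ modulo null forms. Null forms themselves have been studied on Minkowski space, from scattering data, by Nathe--S\'a Barreto \cite{NS} and Nathe \cite{Na}. For a known metric without cut points, Chen--Lu--Zhang \cite{CLZ} recovered nonlinearities $F(x,u)$ that are analytic in $u$.

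Some nonlinear equations are linear in disguise. In Nirenberg's example (see \cite{Kl}), the substitution $v=e^u$ turns $\square_gu+\ip{du}{du}=0$ into $\square_gv=0$. A \emph{point transformation} is a local change of the unknown $\tilde u=\Theta(x,u)$, with $\Theta$ smooth and $\Theta_z>0$. It takes $P$ to the operator $\tilde P=\square_g+\tilde F$ defined by
\[
\tilde P(\Theta(x,u))=\Theta_z(x,u)\,Pu .
\]
We call $P$ \emph{linearizable} at a jet if some point transformation makes $\tilde F$ affine in $(z,p)$ near the corresponding jet. Our only assumption is that
\begin{equation}\label{condNL}
\text{there is no $x\in D$ such that $P$ is linearizable at $(x,0,0)$.}\tag{NL}
\end{equation}
Thus $F$ may vanish over a nowhere dense set, and it may be flat at $u=0$. In comparing two problems, we identify their measurement sets by a given diffeomorphism and use the same curve $\mu$.

\begin{theorem}\label{main}
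For $i=1,2$, let $P^{(i)}$ be an operator \eqref{eqP} on a globally hyperbolic manifold $(M^{(i)},g^{(i)})\supset V$ of dimension $n\ge3$, satisfying \eqref{condNL} in its diamond $D^{(i)}$. Suppose that $L^{(1)}(f)=L^{(2)}(f)$ for all $f\in C_0^\infty(V)$ that are small in some $C^N$ norm. Then there are a diffeomorphism $\Psi:D^{(1)}\to D^{(2)}$, a smooth function $\lambda>0$, and a point transformation $\Theta$ defined near $D^{(1)}\times\{0\}$, such that $\Theta(x,0)=0$ and
\begin{equation}\label{eqgauge}
\Psi^*g^{(2)}=\lambda g^{(1)},\qquad \lambda\,(\Psi^*P^{(2)})(\Theta(x,u))=\Theta_z(x,u)\,P^{(1)}u .
\end{equation}
The second identity holds wherever the $1$-jet of $u$ lies in a certain neighborhood of the zero section. Near $\mu((-1,1))$ we have $\Psi=\mathrm{id}$, $\lambda=1$ and $\Theta(x,z)=z$.
\end{theorem}

These transformations carry small solutions to solutions and change nothing near $\mu$, so measurements made there cannot detect them. The theorem recovers $F$ itself near the zero section, and not only its Taylor series. For \eqref{eqw} the ambiguity is governed by one function.

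\begin{theorem}\label{quad}
For a nonlinearity \eqref{eqw}, condition \eqref{condNL} holds unless $w(x,z)=\nu(z)g^{-1}$ near some $(x_0,0)$, $x_0\in D$, with $\nu$ independent of $x$. If both nonlinearities in Theorem \ref{main} have the form \eqref{eqw}, then
\[
\lambda=\psi^{4/(n-2)},\qquad \square_{g^{(1)}}\psi=0,\qquad \psi=1\text{ near }\mu((-1,1)).
\]
If $\psi\equiv1$, then $\Psi$ is an isometry and $\Psi^*w^{(2)}=w^{(1)}$ near $D^{(1)}\times\{0\}$. This is so if one of the following holds throughout the diamond:
\begin{enumerate}
\item $w^{(1)}(x,0)$ has $n$ distinct complex eigenvalues relative to $g^{(1)}$;
\item $w^{(1)}(x,0)=\nu(x)(g^{(1)})^{-1}$ with $\ip{d\nu}{d\nu}\ne0$;
\item both metrics are Einstein;
\item for some $k\ge0$, the Taylor coefficients of $w^{(1)}$ in $u$ of order less than $k$ are null, the coefficient $\cM^{(1)}$ of $u^k$ is not null, and $\Psi^*\cM^{(2)}=\cM^{(1)}$ as quadratic forms on tangent vectors.
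\end{enumerate}
\end{theorem}

In particular, \eqref{condA} implies \eqref{condNL}, and (3) and (4) extend the isometry statements of \cite{WZ}. The pure null form $\nu(x)\ip{du}{du}$ satisfies \eqref{condNL} whenever $\nu$ is not constant on any open set.

One would like to drop \eqref{condNL}, and to obtain an isometry for all nonlinearities \eqref{eqw} that satisfy it. Neither is possible.

\begin{theorem}\label{counter}
Let $n\ge4$. In each case below there are globally hyperbolic metrics $g^{(1)},g^{(2)}$ on $\R^n$, equal near a time-like geodesic $\mu$, such that $g^{(1)}$ is flat on $D^{(1)}$ and $L^{(1)}=L^{(2)}$.
\begin{enumerate}
\item The metric $g^{(2)}$ is not conformally flat on $D^{(2)}$. Here one may take $F^{(i)}=0$, or $F^{(i)}=\ip{du}{du}_{g^{(i)}}$, or any $F^{(1)}=F^{(2)}$ that vanishes over a certain slab, which can be chosen arbitrarily thin.
\item The metric $g^{(2)}$ is not flat on $D^{(2)}$, and both nonlinearities have the form \eqref{eqw} and satisfy \eqref{condA} in the diamonds.
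\end{enumerate}
\end{theorem}

Earlier counterexamples for the linear wave equation use disjoint data sets \cite{LO} or regions that cannot exchange signals with the measurement set \cite{OS}. In (1) the metrics differ at points that receive signals from $\mu$ and send signals back to it. The diamonds in our examples are not simply connected, and we leave open whether simply connected examples exist.

Several of our tools are due to others. Higher order linearization comes from \cite{KLU}, and interactions of three nearly parallel waves from \cite{CLOP}. The use of subleading terms of Gaussian beams to find a potential comes from \cite{FO}, and the reconstruction of a conformal class from a scattering relation is quoted from \cite{FLO}. Linearizing at nonzero solutions goes back to Isakov \cite{Is}; see also \cite{JNS}. The main new step is a classification of nonlinearities, modulo point transformations, by the order of their three-wave interaction. It accounts for the cancellations caused by null forms, and shows that the interaction vanishes on an open set of jets only if the equation is linearizable there.

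Section \ref{seclin} contains the linearization and the classification. Sections \ref{secbeam} and \ref{secinter} construct the beams and compute their interaction. Theorems \ref{main} and \ref{quad} are proved in Section \ref{secproof}, and Theorem \ref{counter} in Section \ref{seccounter}.

\section{Linearization and normal forms}\label{seclin}
By the standard local theory (see \cite[Section 3.1]{KLU} and \cite{So}), there are $N$ and $\varepsilon$ such that \eqref{eqsource} has a unique smooth solution $u_f$ for every $f$ in the convex set
\[
\cO=\{f\in C_0^\infty(V):\|f\|_{C^N}<\varepsilon\}.
\]
The solution is smooth in the parameters when $f$ varies in a finite dimensional family. We replace $M$ by the globally hyperbolic manifold $M(T_0)$. When two operators are compared, we assume that $L^{(1)}=L^{(2)}$ on $\cO$.

Fix $f\in\cO$. The linearization of $P$ at $u_f$ is
\[
E=E_f=\square_g+\ip{A}{d\,\cdot}+q,\qquad A=F_p,\quad q=F_z,
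\]
with $F_p,F_z$ evaluated on the jet $j^1u_f$. Its causal inverse $Q$ is continuous on smooth functions supported in the future of a fixed compact set \cite{BGP}. The derivative of $L$ at $f$ is $f'\mapsto Qf'|_V$.

\begin{lemma}\label{lemV}
On $V$ we have $E^{(1)}_f=E^{(2)}_f$, and hence $g^{(1)}=g^{(2)}$.
\end{lemma}
\begin{proof}
If $v\in C_0^\infty(V)$ and $f'=E^{(1)}v$, then $Q^{(2)}f'=Q^{(1)}f'=v$ on $V$. Apply $E^{(2)}$.
\end{proof}

Let $f_0,\dots,f_3\in C_0^\infty(V)$. Put $v_j=Qf_j$ for $j=1,2,3$, and let $v_0$ solve $E^tv_0=f_0$ and vanish outside $J^-(\supp f_0)$. Let $F''$ and $F'''$ be the second and third differentials of $F$ in $(z,p)$ along $j^1u_f$, acting on $1$-jets of functions. Differentiating \eqref{eqsource} three times gives
\begin{equation}\label{eqI}
\begin{split}
\cI&:=-\int f_0\,\p_{\eps_1}\p_{\eps_2}\p_{\eps_3}L(f+\eps_1f_1+\eps_2f_2+\eps_3f_3)\big|_{\eps=0}\,dV_g\\
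&=\int v_0\Big\{F'''(v_1,v_2,v_3)-\sum F''\big(v_j,QF''(v_k,v_l)\big)\Big\}dV_g .
\end{split}
\end{equation}
Sums involving $j,k,l$ run over the cyclic permutations of $(1,2,3)$. The integrand has compact support. We extend $\cI$ to complex sources by multilinearity. By Lemma \ref{lemV}, $\cI^{(1)}=\cI^{(2)}$.

Under a point transformation,
\begin{equation}\label{eqtrans}
\tilde F(x,\Theta,\Theta_zp+d_x\Theta)=\Theta_zF-\Theta_{zz}\ip pp-2\ip{d_x\Theta_z}p-\square_g\Theta ,
\end{equation}
where $\square_g$ acts in $x$. Hence $\tilde A=A-2d\log\Theta_z(x,u_f(x))$, and $\tilde E\Theta_z=\Theta_zE$ away from $\supp f$. Conjugating $E$ by a positive function does not change
\begin{equation}\label{eqinv}
dA\qquad\text{or}\qquad \hat q=q-\tfrac12\Div A-\tfrac14\ip AA .
\end{equation}

We now assign a \emph{type} to most jets. In the following list, $\ne$ refers to the given jet and $\equiv$ to a neighborhood of it.
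\begin{itemize}
\item Type $3$: $F_{ppp}\ne0$.
\item Type $2$: $F_{ppp}\equiv0$ and $F_{pp}$ is not null.
\end{itemize}
Suppose instead that $F_{pp}\equiv2\nu g^{-1}$. Symmetry of $F_{ppp}$ forces $\nu_p\equiv0$. By \eqref{eqtrans}, a solution of $\Theta_{zz}=\nu\Theta_z$ brings $F$ locally to the form
\begin{equation}\label{eqbc}
F=\ip{b(x,z)}p+c(x,z).
\end{equation}
The remaining types are defined through this form.
\begin{itemize}
\item Type $1$: $b_z\ne0$ and $b_{zz}\ne0$.
\item Type $0$: either $b_z\ne0$ and $b_{zz}\equiv0$, or $b_z\equiv0$ and $c_{zzz}\neq0$.
\item Type $-2$: $b_z\equiv0$, $c_{zzz}\equiv0$ and $c_{zz}\ne0$.
\item Type $-\infty$: $b_z\equiv0$ and $c_{zz}\equiv0$.
\end{itemize}
Two reductions to \eqref{eqbc} differ by a transformation that is affine in $z$, and by \eqref{eqtrans} this preserves the conditions. So each type is an open condition, invariant under point transformations. Type $-\infty$ means that $P$ is linearizable.

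\begin{lemma}\label{lemtype}
Every jet at which $P$ is not linearizable is a limit of jets of finite type. In particular, the jets that have a type form an open dense set.
\end{lemma}
\begin{proof}
Consider an open set containing no jet of finite type. There $F_{ppp}=0$, so $F_{pp}$ is null, so we may use \eqref{eqbc} locally. If $b_z\ne0$ on an open subset, that subset contains a jet of type $1$ or $0$. Hence $b_z=0$. It follows in turn that $c_{zzz}=0$ and $c_{zz}=0$.
\end{proof}

Given $y\notin\supp f$, we \emph{normalize} $P$ at $(y,f)$ as follows. First replace $P$ by $u\mapsto P(u_f+u)-f$, so that the background solution is zero. Then solve
\[
\p_z^2\Theta_0=\frac{\tr_gF_{pp}(x,z,0)}{2n}\,\p_z\Theta_0,\qquad \Theta_0(x,0)=0,\quad \p_z\Theta_0(x,0)=1.
\]
Apply $\Theta=z+\chi(x)(\Theta_0-z)$, where $\chi=1$ near $y$ and $\chi$ has small support. This does not change $E$. Nor does it change $\cI$, provided that $\supp\chi$ avoids the supports of all the sources. Afterwards $F_{pp}(x,0,0)$ is trace free for $x$ near $y$. If $j^1u_f(y)$ has type at most $2$, then $F_{pp}$ is trace free near $(y,0,0)$. If it has type at most $1$, then \eqref{eqbc} holds there.

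\section{The construction of Gaussian beams}\label{secbeam}
A light-like geodesic segment is \emph{regular} if it ends strictly before the first cut point of its initial point. We use the following facts about globally hyperbolic manifolds \cite[Chapter 9]{BEE}. Regularity is preserved by time reversal, by small perturbations, and by passing to subsegments. A regular segment is the only causal curve between its endpoints. A proper subsegment of an achronal light-like segment is regular.

Let $\Gamma_y^-$ be the set of light-like covectors at $y$, of either time orientation, that are tangent to a regular future-pointing segment from $V$ to $y$. Define $\Gamma^+_y$ in the same way with segments from $y$ to $V$. The unions $\Gamma^\pm$ of these sets are open in the light cone bundle.

\begin{lemma}\label{lemgeo}
For $y\in D$, the sets $\Gamma_y^\pm$ are nonempty. Suppose a regular segment ends at $y$ and another starts at $y$ in a different direction. If the first is extended to the future and the second to the past, the resulting rays meet only at $y$.
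\end{lemma}
\begin{proof}
If $y$ lies on $\mu$, use short segments. Otherwise, let $s$ be the largest parameter with $y\in J^+(\mu(s))$. Then $|s|<1$, and an achronal light-like segment joins $\mu(s)$ to $y$. Shorten it slightly at its initial point. The argument for $\Gamma_y^+$ is symmetric. Finally, a second common point of the rays would lie on one of the two regular segments and be joined to $y$ by two different light-like geodesics, which is impossible.
\end{proof}

We recall the construction of beams; see \cite{Ra,FO,FLO}. The notation $O(h^\infty)$ refers to all derivatives on compact sets, and $\imath^2=-1$. Let $\gamma$ be a light-like geodesic through $x\in V$. There is a function
\[
U=e^{\imath\varphi/h}a,\qquad a\sim a_0+ha_1+\cdots,
\]
supported in a thin tube about $\gamma$, with $EU=O(h^\infty)$. The phase vanishes on $\gamma$ and satisfies $\im\varphi\ge c\operatorname{dist}(\cdot,\gamma)^2$ locally, with $c>0$. Along $\gamma$, $\nabla\varphi$ is any prescribed nonzero parallel tangent field; for past-pointing fields one replaces $\varphi$ by $-\bar\varphi$. The equations $\ip{d\varphi}{d\varphi}=0$ and
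\begin{equation}\label{eqtransport}
2\ip{d\varphi}{da_k}+(\square_g\varphi+\ip A{d\varphi})a_k=\imath Ea_{k-1},\qquad a_{-1}=0,
\end{equation}
hold to infinite order on $\gamma$, and $a_0\ne0$ on $\gamma$. The Taylor coefficients solve ordinary differential equations along $\gamma$. Thus a beam given near $x$ extends along all of $\gamma$, regardless of conjugate points.

Let $\chi$ be a function on the tube that passes from $0$ to $1$ in a small ball in $V$, just after $x$. The \emph{beam source} $f_h=[E,\chi]U$ is supported in this ball, and
\[
Qf_h=\chi U+O(h^\infty).
\]
This wave is concentrated on the future ray from $x$. Using $E^t$ and reversing time, we get waves $v_0$ concentrated on past rays.

By Lemma \ref{lemV}, the same beam sources serve for both operators, and the two waves they produce agree on $V$. The wave is $O(h^\infty)$ off its ray. On the ray, beyond the support of the source, it satisfies
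\begin{equation}\label{eqonray}
v=a_0+ha_1+O(h^2),\qquad h\,dv=\imath a_0\,d\varphi+O(h).
\end{equation}
Therefore two light-like vectors over $V$ are tangent to the same geodesic in $M^{(1)}$ if and only if they are in $M^{(2)}$.

\begin{lemma}\label{lemjet}
Let $y\in D$ and $f\in\cO$. There are finitely many real $f_j\in C_0^\infty(V\setminus\{y\})$ such that $(x,\eps)\mapsto j^1u_{f+\sum\eps_jf_j}(x)$ is a submersion at $(y,0)$.
\end{lemma}
\begin{proof}
Suppose $cv(y)+\ip X{dv(y)}=0$ whenever $v=Qf'$ with $f'\in C_0^\infty(V\setminus\{y\})$. By \eqref{eqonray}, $\ip X\xi=0$ for all $\xi\in\Gamma_y^-$. An open subset of the light cone spans $T^*_yM$, so $X=0$. Then \eqref{eqonray} gives $c=0$. Thus the jets $j^1v(y)$ span all $1$-jets at $y$.
\end{proof}

\section{The nonlinear interaction of Gaussian beams}\label{secinter}
Let $\xi,\eta\in T^*_yM$ be future-pointing and light-like, with $\ip\xi\eta=-\frac12$. Let $e$ be a unit covector orthogonal to both. Then
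\[
\zeta(\theta)=\xi+\theta e+\theta^2\eta,\qquad\theta\in\R,
\]
is light-like. Every light-like direction other than that of $\eta$ is obtained for some $e$ and $\theta$. For distinct $\theta_1,\theta_2,\theta_3$ put
\[
\kappa_j=\frac1{(\theta_j-\theta_k)(\theta_j-\theta_l)},\qquad \xi_j=\kappa_j\zeta(\theta_j),\qquad\xi_0=-\eta.
\]
Since $\sum\kappa_j=\sum\kappa_j\theta_j=0$ and $\sum\kappa_j\theta_j^2=1$, we have
\[
\xi_1+\xi_2+\xi_3=\eta,\qquad\ip{\eta-\xi_j}{\eta-\xi_j}=\kappa_j.
\]
We call $(\xi_0,\dots,\xi_3)$ a \emph{configuration}. Any four distinct, linearly dependent light-like directions come from a configuration.

Normalize $P$ at $(y,f)$ and evaluate all derivatives of $F$ at $(y,0,0)$. Write $C=F_{ppp}$, $W=F_{pp}$ and $W'=F_{zpp}$. The symbols of $F''$ and $F'''$ are
\begin{align*}
B(\zeta,\zeta')&=F_{zz}+\imath\ip{F_{zp}}{\zeta+\zeta'}-W(\zeta,\zeta'),\\
B_3&=F_{zzz}+\imath\ip{F_{zzp}}\eta-\sum W'(\xi_k,\xi_l)-\imath C(\xi_1,\xi_2,\xi_3).
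\end{align*}
Define the \emph{interaction amplitude}
\[
\cA=B_3+\sum\frac{B(\xi_j,\eta-\xi_j)B(\xi_k,\xi_l)}{\ip{\eta-\xi_j}{\eta-\xi_j}},
\]
and let $\cA_m$ be its part that is homogeneous of degree $m$ in the covectors. For all types,
\begin{align*}
\cA_3&=-\imath C(\xi_1,\xi_2,\xi_3),\\
\cA_2&=-\sum W'(\xi_k,\xi_l)+\sum\kappa_j^{-1}W(\xi_j,\eta-\xi_j)W(\xi_k,\xi_l).
\end{align*}
Let $s_1,s_2$ be the first two elementary symmetric polynomials in $\theta_1,\theta_2,\theta_3$. Then $\sum\kappa_j^{-1}=\sum\theta_j^2-s_2>0$. For the lower types, the leading amplitudes are
\begin{equation}\label{eqlow}
\begin{aligned}
\cA_1&=\imath\ip{b_{zz}}\eta&&\text{in type }1,\\
\cA_0&=c_{zzz}+\ip{b_z}\eta\ip{b_z}{3\xi+s_1e+s_2\eta}&&\text{in type }0,\\
\cA_{-2}&=c_{zz}^2\textstyle\sum\kappa_j^{-1}&&\text{in type }-2.
\end{aligned}
\end{equation}

We shall often take $(\theta_1,\theta_2,\theta_3)=(-r,0,r)$ and let $r\to0$. Then $(\kappa_1,\kappa_2,\kappa_3)=r^{-2}(\frac12,-1,\frac12)$. With $K=\kappa_1\kappa_2\kappa_3=-r^{-6}/4$, the formulas above give
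\begin{equation}\label{eqlimit}
\begin{gathered}
K^{-1}\cA_3\to-\imath C(\xi,\xi,\xi),\qquad K^{-1}\cA_2\to-3W(\xi,\xi)^2,\qquad K^{-1}\cA_1\to0,\\
r^4\sum W'(\xi_k,\xi_l)\to-\tfrac34W'(\xi,\xi).
\end{gathered}
\end{equation}

\begin{lemma}\label{lemamp}
A linear combination of amplitudes that vanishes on a nonempty open set of configurations vanishes identically. If $j^1u_f(y)$ has finite type $m$, then $\cA_m\ne0$ on an open dense set of configurations.
\end{lemma}
\begin{proof}
After multiplication by a power of $\prod(\theta_j-\theta_k)$, the amplitudes are polynomial in $\theta$ and analytic in $(\xi,\eta,e)$. The parameter space is connected once we identify $(e,\theta)$ with $(-e,-\theta)$. This proves the first claim.

It remains to see that $\cA_m$ is not identically zero. For $m\le2$ this follows from \eqref{eqlow} and \eqref{eqlimit}. If $\cA_3$ vanishes identically, divide by $\kappa_1\kappa_2\kappa_3$ and let $\theta_1,\theta_2\to0$. We get $C(\xi,\xi,\xi')=0$ for all light-like $\xi,\xi'$. Hence $C(\xi',\cdot,\cdot)=\ell(\xi')g^{-1}$ for a linear form $\ell$. Symmetry of $C$ gives $\ell(\xi')\xi=\ell(\xi)\xi'$, so $\ell=0$ and $C=0$.
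\end{proof}

Now let $f_1,f_2,f_3$ be beam sources for future rays $\gamma_1,\gamma_2,\gamma_3$, and let $f_0$ be a beam source for a past ray $\gamma_0$. Assume that the rays lie on four distinct geodesics. Denote the phases by $\varphi_j$ and the terms of the amplitudes by $a_{j,0},a_{j,1},\dots$.

\begin{prop}\label{propinter}
\begin{enumerate}
\item If the four rays have no common point, then $\cI=O(h^\infty)$.
\item Suppose they have exactly one common point $y$, outside the supports of $f,f_0,\dots,f_3$ and beyond the cutoffs of the beams. Suppose the $d\varphi_j(y)=\xi_j$ form a configuration and $j^1u_f(y)$ has type $m$. If $m=-\infty$, then $\cI=O(h^\infty)$. Otherwise
\[
\cI=c\,h^{n/2-m}\prod_{j=0}^3a_{j,0}(y)\,\big(\cA_m+O(h)\big),
\]
where $c\neq0$ depends only on $g$ and the phases.
\item In the setting of (2), consider two normalized operators of the same finite type $m$, with the same $g$ and $A$. Use the same $\varphi_j$ and $a_{j,0}$ for both, and write $a^{(2)}_{j,1}-a^{(1)}_{j,1}=\sigma_ja_{j,0}$ at $y$. Assume that one of the following holds at $(x,0,0)$ for all $x$ near $y$, with a fixed sign:
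\begin{itemize}
\item $m=3$ and $C^{(1)}=C^{(2)}$;
\item $m=2$, $W^{(1)}=\pm W^{(2)}$ and $W'^{(1)}=W'^{(2)}$;
\item $m=0$, $b^{(1)}_z=b^{(2)}_z=0$ and $c^{(1)}_{zzz}=c^{(2)}_{zzz}$;
\item $m=-2$ and $c^{(1)}_{zz}=\pm c^{(2)}_{zz}$.
\end{itemize}
If $\cI^{(1)}=\cI^{(2)}$, then
\begin{equation}\label{eqsub}
(\sigma_0+\sigma_1+\sigma_2+\sigma_3)\cA_m+\cA^{(2)}_{m-1}-\cA^{(1)}_{m-1}=0.
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Only a compact set contributes to \eqref{eqI}, and $\gamma_k\cap\gamma_l$ is finite there. The function $F''(v_k,v_l)$ is $O(h^\infty)$ away from $\gamma_k\cap\gamma_l$. Near a point of intersection it has the form $e^{\imath\varphi/h}a$, where $\varphi=\varphi_k+\varphi_l$ and $a$ has an expansion in powers of $h$. We may cut $a$ off to a small neighborhood of that point. Two nonparallel light-like covectors are never orthogonal, so $\ip{d\varphi}{d\varphi}\ne0$ on this neighborhood. We have
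\begin{equation}\label{eqconj}
e^{-\imath\varphi/h}Ee^{\imath\varphi/h}=-h^{-2}\ip{d\varphi}{d\varphi}+\imath h^{-1}\big(2\ip{d\varphi}{d\,\cdot}+\square_g\varphi+\ip A{d\varphi}\big)+E .
\end{equation}
This operator can be inverted term by term without enlarging supports. Hence, modulo $O(h^\infty)$, $QF''(v_k,v_l)$ is a finite sum of terms
\[
e^{\imath\varphi/h}\tilde a,\qquad \tilde a=-h^2\ip{d\varphi}{d\varphi}^{-1}a+\text{terms of lower order},
\]
localized at the points of $\gamma_k\cap\gamma_l$. The integrand of \eqref{eqI} is therefore $O(h^\infty)$ away from the common points of the four rays. This proves (1).

For (2), normalize $P$ at $(y,f)$. In type $-\infty$, $F''$ and $F'''$ vanish near $y$. In type $m>-\infty$, the coefficients that could contribute a power larger than $h^{-m}$ vanish identically near $y$. So the integrand has the form
\[
e^{\imath S/h}h^{-m}(G_0+hG_1+\cdots),\qquad S=\sum_{j=0}^3\varphi_j,\qquad G_0(y)=\cA_m\prod_{j=0}^3a_{j,0}(y).
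\]
Here $S(y)=0$, $dS(y)=0$, and $\im S''(y)$ is positive definite. Stationary phase \cite[Theorem 7.7.5]{Ho} gives (2).

For (3), note that \eqref{eqI} and $\cA$ do not change if $F''$ is replaced by $-F''$. So we may take the sign to be $+$. Then $G_0^{(1)}=G_0^{(2)}$ in a neighborhood of $y$. The terms of $G_1$ are of three kinds. The first kind involves only $A$, the phases, the $a_{j,0}$, the coefficients assumed equal, and their derivatives. These terms cancel in the difference. The second kind is obtained from $G_0$ by replacing one $a_{j,0}$ by $a_{j,1}$. The third kind sums at $y$ to $\cA_{m-1}\prod a_{j,0}$. By \eqref{eqconj}, the potential $q$ affects $\tilde a$ only at relative order $h^2$, so it gives no further term. Thus $(G_1^{(2)}-G_1^{(1)})(y)$ is $\prod a_{j,0}(y)$ times the left side of \eqref{eqsub}. Apply stationary phase to the difference of the integrands.
\end{proof}

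\section{Proof of the main theorems}\label{secproof}
We first find the conformal class. We then show that the linearizations of the two equations at each background solution are conjugate, and integrate this relation.

Let $\mu_{\rm in},\mu_{\rm out}$ be future-pointing time-like arcs in $V$. Assume that the initial and final points of $\mu_{\rm out}$ lie in the chronological past of the corresponding points of $\mu_{\rm in}$. Let $\Omega_{\rm in},\Omega_{\rm out}\subset V$ be sufficiently thin Fermi coordinate tubes about slight extensions of these arcs. Let $\mathbb D$ be the diamond from the initial point of $\mu_{\rm in}$ to the final point of $\mu_{\rm out}$.

Consider quadruples $(X_0,\dots,X_3)$ of future-pointing light-like vectors, with $X_0$ over $\Omega_{\rm out}$ and the others over $\Omega_{\rm in}$. They determine a past ray $\gamma_0$ and future rays $\gamma_1,\gamma_2,\gamma_3$. A set $R$ of quadruples is a \emph{three-to-one scattering relation} if it has two properties.
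\begin{itemize}
\item[(R1)] The four rays of any quadruple in $R$ have a common point.
\item[(R2)] $R$ contains every quadruple whose rays lie on distinct geodesics and reach a common point strictly before their first cut points, with the tangent of $\gamma_0$ there in the span of the other three tangents.
\end{itemize}

\begin{theorem}[{\cite[Theorem 1.3]{FLO}}]\label{thmFLO}
Let $n\ge3$. Suppose that two globally hyperbolic metrics agree on $\Omega_{\rm in}\cup\Omega_{\rm out}$, and that the same set $R$ is a three-to-one scattering relation for both. Then there is a conformal diffeomorphism $\mathbb D^{(1)}\to\mathbb D^{(2)}$ that is the identity on $\Omega_{\rm in}\cap\mathbb D^{(1)}$.
\end{theorem}

\begin{prop}\label{propconf}
Under the hypotheses of Theorem \ref{main}, there is a conformal diffeomorphism $\Psi:D^{(1)}\to D^{(2)}$ equal to the identity near $\mu((-1,1))$.
\end{prop}
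\begin{proof}
Fix $-1<a<b<1$. Take $\mu_{\rm in}$ to be a subarc of $\mu$ containing $\mu([a,b])$, and $\mu_{\rm out}$ a small displacement of another subarc. We can arrange that the closures of the tubes lie in both diamonds and that $\mu([a,b])\subset\mathbb D^{(i)}$.

Let $R_0$ consist of the quadruples on four distinct geodesics for which some $f\in\cO$ and some beam sources along the rays give an $\cI$ that is not $O(h^\infty)$. By Sections \ref{seclin} and \ref{secbeam}, $R_0$ is the same for both operators. Let $R$ be its closure in the set of quadruples.

Property (R1) holds on $R_0$ by Proposition \ref{propinter}(1). It passes to the closure, because the common points lie in the compact set $J^+(\overline{\Omega_{\rm in}})\cap J^-(\overline{\Omega_{\rm out}})$, and the rays leave that set in locally uniformly bounded parameter time.

For (R2), take such a quadruple with common point $y$; note that $y\in D$. Moving the base points slightly along the geodesics, we may assume that the four segments are regular and have positive length. Their directions at $y$ come from a configuration. By \eqref{condNL} and Lemmas \ref{lemtype} and \ref{lemjet}, there are $y'$ arbitrarily close to $y$ and $f\in\cO$ such that $y'\notin\supp f$ and $j^1u_f(y')$ has finite type $m$. By Lemma \ref{lemamp}, there is a configuration at $y'$ close to the given one with $\cA_m\ne0$. Its geodesics give a nearby quadruple with regular segments. By Lemma \ref{lemgeo} and Proposition \ref{propinter}(2), that quadruple belongs to $R_0$. This proves (R2) in both manifolds.

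Theorem \ref{thmFLO} now applies. Since diamonds are causally convex, its map restricts to a conformal diffeomorphism between the two sets $I(\mu(a),\mu(b))$. In dimension at least three, conformal maps of a connected manifold that agree on an open set agree everywhere \cite[Chapter I]{Ko}. So these maps are compatible as $a\to-1$ and $b\to1$, and their union is $\Psi$.
\end{proof}

Write $\Psi^*g^{(2)}=\lambda g^{(1)}$, $g=g^{(1)}$ and $D=D^{(1)}$. Until Theorem \ref{main} is proved, we replace $P^{(2)}$ by $\lambda\Psi^*P^{(2)}$, which has the form \eqref{eqP} with metric $g$ and satisfies \eqref{condNL}. We also shrink $V$ to a connected neighborhood of $\mu((-1,1))$ in $D$ on which $\Psi=\mathrm{id}$, and hence $\lambda=1$. The diamond is globally hyperbolic and causally convex. Thus Sections \ref{seclin}--\ref{secinter} apply with $M=D$, and still $L^{(1)}=L^{(2)}$.

For a background $f$, put $\omega_f=\frac12(A^{(1)}-A^{(2)})$, a one-form that vanishes on $V$. For $\xi\in\Gamma_y^-$ and $\eta\in\Gamma_y^+$ define
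\[
\alpha(y,\xi)=\exp\int_{V}^y\omega_f,\qquad\beta(y,\eta)=\exp\int_y^{V}\omega_f ,
\]
integrating along the corresponding regular segments. We use the same phases for both operators. By \eqref{eqtransport}, $\alpha$ and $\beta$ are the ratios $a_0^{(2)}(y)/a_0^{(1)}(y)$ for incoming and outgoing beams. Since the waves agree on $V$, the integral of $\omega_f$ over any light-like segment with both ends in $V$ is zero. Hence $\alpha$ and $\beta$ do not depend on the endpoint in $V$. They are smooth and depend only on $y$ and the direction.

Call a configuration at $y$ \emph{admissible} if $\eta\in\Gamma_y^+$ and $\xi_1,\xi_2,\xi_3\in\Gamma^-_y$. These configurations form a nonempty open set. Let $y\notin\overline V$, and suppose that both jets $j^1u^{(i)}_f(y)$ have a type. Proposition \ref{propinter}(2) and Lemmas \ref{lemgeo} and \ref{lemamp} show that the two types are equal. If their common value $m$ is finite, we call $(y,f)$ a \emph{good pair}. In that case
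\begin{equation}\label{eqlead}
\cA_m^{(1)}=\beta(\eta)\alpha(\xi_1)\alpha(\xi_2)\alpha(\xi_3)\,\cA_m^{(2)}
\end{equation}
for all admissible configurations. For fixed $f$, being good of type $m$ is an open condition on $y$.

\begin{lemma}\label{lemgood}
\begin{enumerate}
\item If $y\notin\overline V$ and one of the $P^{(i)}$ is not linearizable at $j^1u^{(i)}_f(y)$, then $(y,f)$ is a limit of good pairs whose sources lie in a finite dimensional family.
\item Let $G(y,f)$ be either $dA^{(1)}-dA^{(2)}$ or $\hat q^{(1)}-\hat q^{(2)}$, evaluated at $y$. If $G$ vanishes at all good pairs, then it vanishes on $D\times\cO$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), choose one family for which Lemma \ref{lemjet} holds for both operators. By Lemma \ref{lemtype}, the parameters $(x,\eps)$ at which the given operator has finite type form an open set accumulating at $(y,0)$. Those at which the other operator has a type are dense near $(y,0)$.

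For (2), note that $G=0$ over $\overline V$ by Lemma \ref{lemV}. Fix $y\notin\overline V$ and $f\in\cO$. Let $Z$ be the set of $s\in[0,1]$ for which at least one $P^{(i)}$ is not linearizable at $j^1u^{(i)}_{sf}(y)$. It is closed, it contains $0$ by \eqref{condNL}, and $G(y,sf)=0$ on $Z$ by (1). Let $s\notin Z$. For $s'$ near $s$, each $E^{(i)}_{s'f}$ is conjugate near $y$ to a linear operator independent of $s'$. By the invariance of \eqref{eqinv}, the continuous function $s\mapsto G(y,sf)$ is locally constant off $Z$. Hence it vanishes on $[0,1]$.
\end{proof}

\begin{prop}\label{propA}
For each $f\in\cO$ there is a smooth $\rho_f>0$ on $D$ such that $\omega_f=d\log\rho_f$ and $\rho_f=1$ on $V$.
\end{prop}
\begin{proof}
We claim that at a good pair of type $m$, $\beta$ is independent of the direction if $m\ge2$, and $\alpha$ is independent of the direction if $m\le1$.

If $m=3$, divide \eqref{eqlead} by $\kappa_1\kappa_2\kappa_3$ and let $\theta_1,\theta_2\to0$. If $m=2$, use \eqref{eqlimit}. We obtain, respectively,
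\begin{align}
C^{(1)}(\xi,\xi,\xi')&=\beta(\eta)\alpha(\xi)^2\alpha(\xi')\,C^{(2)}(\xi,\xi,\xi'),\label{eqC}\\
W^{(1)}(\xi,\xi)^2&=\beta(\eta)\alpha(\xi)^3\,W^{(2)}(\xi,\xi)^2.\label{eqW}
\end{align}
By homogeneity and continuity, these hold for all $\xi,\xi'\in\Gamma^-_y$ and $\eta\in\Gamma_y^+$. The last factors are nonzero for generic $\xi,\xi'$, as in the proof of Lemma \ref{lemamp}. This proves the claim for $m\geq2$.

If $m=1$ or $m=-2$, then by \eqref{eqlow} the ratio $\cA^{(1)}_m/\cA_m^{(2)}$ depends only on $\eta$. Fixing a generic $\eta$ and letting $r\to0$, we see that $\alpha(\xi)^3$ is constant.

If $m=0$, fix $\eta\in\Gamma^+_y$ that is not orthogonal to any nonzero $b_z^{(i)}$. For any $\xi$ and $e$, both $\cA^{(i)}_0$ are then nonzero polynomials in $(\theta_1,\theta_2,\theta_3)$ of degree at most two. Fix generic $\theta_2,\theta_3$ in \eqref{eqlead}. This shows that $\alpha(\zeta(\theta))=p_1(\theta)/p_2(\theta)$ on the whole set $\{\theta:\zeta(\theta)\in\Gamma_y^-\}$, with coprime polynomials $p_1,p_2$. Thus
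\[
\cA_0^{(1)}\prod_{j=1}^3p_2(\theta_j)=\beta(\eta)\,\cA_0^{(2)}\prod_{j=1}^3p_1(\theta_j)
\]
as polynomials. The two products are coprime, so each divides a nonzero polynomial of degree at most two. Hence $p_1$ and $p_2$ are constant. Any two directions different from that of $\eta$ lie on a common curve $\zeta$, so the claim follows.

The claim holds at all $x$ near $y$. Suppose, for instance, that $\alpha(x,\xi)=\rho(x)$ there. Differentiating along the geodesics gives $\ip{\omega_f-d\log\rho}\xi=0$ for $\xi\in\Gamma_x^-$. Thus $\omega_f=d\log\rho$ near $y$. The case of $\beta$ is the same. By Lemma \ref{lemgood}(2), $\omega_f$ is closed on $D$ for every $f$.

It remains to prove exactness. By Stokes' theorem, $\alpha$ and $\beta$ are now locally constant in the direction. At a good pair, \eqref{eqlead} and Lemma \ref{lemamp} therefore show that $\cA^{(1)}_m$ is a fixed multiple of $\cA_m^{(2)}$ on all configurations. It follows that $\beta(\eta)\alpha(\xi)^3$ is constant, so $\alpha$ is constant on all of $\Gamma_y^-$.

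By \eqref{condNL}, Lemma \ref{lemgood}(1) and the openness of $\Gamma^-$, the same holds for $f=0$ at every $y\notin\overline V$. On $V$ we have $\alpha=1$, and continuity takes care of $\p V$. Thus for $f=0$ the function $\rho_0=\alpha$ is well defined and smooth on $D$, and $\omega_0=d\log\rho_0$.

For general $f$, we have $\omega_f=\omega_0$ outside $J^+(\supp f)$. That region contains a Cauchy hypersurface of $D$, onto which $D$ deformation retracts. So the closed form $\omega_f-\omega_0$ is exact. Finally, $\omega_f$ vanishes on the connected set $V$, so we can normalize $\rho_f=1$ there.
\end{proof}

\begin{prop}\label{propq}
For each $f\in\cO$ we have $E^{(2)}_f\rho_f=\rho_fE^{(1)}_f$ on $D$.
\end{prop}
\begin{proof}
By Proposition \ref{propA} and Lemma \ref{lemgood}(2), it suffices to prove that $\delta=\hat q^{(2)}-\hat q^{(1)}$ vanishes at a good pair $(y,f)$. Apply the point transformation $z\mapsto z/\rho_f$ to $P^{(2)}$. This changes neither $L^{(2)}$ nor the types. Now $E^{(2)}=E^{(1)}+\delta$ and $\alpha=\beta=1$. Normalize both operators at $(y,f)$.

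By \eqref{eqtransport}, corresponding beams have the same $a_0$, and along the ray
\[
a_1^{(2)}-a_1^{(1)}=\sigma a_0,\qquad \sigma=\frac\imath2\int\delta\,ds.
\]
The integral starts in $V$, and the ray is parametrized with velocity $\nabla\varphi$. As before, the starting point does not matter. We obtain smooth functions $\sigma^\pm$ on $\Gamma^\pm$, homogeneous of degree $-1$. If either of them vanishes over a neighborhood of $y$, differentiation along the rays gives $\delta(y)=0$. The identities derived below hold at all points near $y$, so it is enough to show that $\sigma^+$ or $\sigma^-$ vanishes over $y$, with the choice fixed by an open condition.

In \eqref{eqsub} we have $\sigma_0=\sigma^+(y,-\eta)$, which we also write as $\sigma_0(\eta)$. The other terms satisfy $\sigma_j=\sigma^-(y,\xi_j)=O(r^2)$ as $r\to0$.

\emph{Type $3$.} By \eqref{eqC} and the proof of Lemma \ref{lemamp}, $C^{(1)}=C^{(2)}=C$ near $y$. So \eqref{eqsub} applies. Divide it by $K$ and use \eqref{eqlimit} to get
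\begin{equation}\label{eqthree}
\imath C(\xi,\xi,\xi)\,\sigma_0(\eta)=3W^{(1)}(\xi,\xi)^2-3W^{(2)}(\xi,\xi)^2,\qquad\ip\xi\eta=-\tfrac12.
\end{equation}
Suppose first that $C(\xi,\xi,\xi)$ does not vanish on the whole light cone. By homogeneity in $\xi$, \eqref{eqthree} shows that
\begin{equation}\label{eqindep}
\sigma_0(\eta)\ip\xi\eta\ \text{ is independent of $\eta$, for $\xi$ in an open subset of the cone.}
\end{equation}

Otherwise the cubic form is divisible by $\ip\xi\xi$, so $C(\xi_1,\xi_2,\xi_3)=\sum\ell(\xi_j)\ip{\xi_k}{\xi_l}$ with a linear form $\ell\ne0$. Since $\ip{\xi_k}{\xi_l}=\kappa_j/2$, we have $r^4\cA_3\to-\frac34\imath\ell(\xi)$. By \eqref{eqthree} and analyticity, one of the trace free forms $W^{(1)}\pm W^{(2)}$ vanishes on the cone at $y$, and is therefore zero there. The terms quadratic in $W$ then cancel in \eqref{eqsub}. Multiplying by $r^4$ and letting $r\to0$, we find
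\[
\imath\ell(\xi)\sigma_0(\eta)=(W'^{(2)}-W'^{(1)})(\xi,\xi),\qquad\ip\xi\eta=-\tfrac12.
\]
This again implies \eqref{eqindep}.

By \eqref{eqindep}, $\sigma_0(\eta)\eta=\sigma_0(\eta')\eta'$ for any future-pointing $\eta,\eta'\in\Gamma_y^+$. Taking them nonparallel gives $\sigma^+=0$.

\emph{Type $2$.} By \eqref{eqW}, the nonzero trace free forms satisfy $W^{(1)}=\pm W^{(2)}$ near $y$, with a fixed sign. Then \eqref{eqlead} and the last limit in \eqref{eqlimit} show that $W'^{(1)}-W'^{(2)}$ is null. It is also trace free, so it vanishes. Thus \eqref{eqsub} applies. Dividing by $K$ and letting $r\to0$ gives $W^{(1)}(\xi,\xi)^2\sigma_0=0$. Hence $\sigma^+=0$.

\emph{Types at most $1$.} Point transformations change $A$ by exact forms. So Proposition \ref{propA}, applied to nearby sources, shows that $b^{(1)}(x,u^{(1)})-b^{(2)}(x,u^{(2)})$ is closed near $y$ for the corresponding solutions $u^{(i)}$ of the normalized equations. Differentiate in the direction of a beam source supported away from $y$. This gives
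\[
d\big(b_z^{(1)}v^{(1)}-b_z^{(2)}v^{(2)}\big)=0\quad\text{near }y.
\]
The leading term in $h$ yields $\xi\wedge(b^{(1)}_z-b_z^{(2)})=0$ for $\xi\in\Gamma^-$. Therefore $b^{(1)}_z=b^{(2)}_z=b_z$ near $y$. Now $d(b_z(v^{(1)}-v^{(2)}))=0$, and the leading term of this identity gives
\[
\sigma^-(y,\xi)\,\xi\wedge b_z=0.
\]
If $b_z(y)\ne0$, we conclude that $\sigma^-=0$.

If $b_z(y)=0$, the definition of the types gives $b^{(i)}_z\equiv0$ and $m\in\{0,-2\}$. By \eqref{eqlead}, near $y$ we have $c^{(1)}_{zzz}=c^{(2)}_{zzz}$ if $m=0$, and $c^{(1)}_{zz}=\pm c^{(2)}_{zz}$ if $m=-2$. In both cases $\cA_m\ne0$ and $\cA^{(i)}_{m-1}=0$. So \eqref{eqsub} says that $\sum_{j=0}^3\sigma_j=0$, and letting $r\to0$ gives $\sigma^+=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Since $\rho_f=1$ on $V$, Proposition \ref{propq} implies $Q^{(2)}_ff'=\rho_fQ_f^{(1)}f'$ on $D$ for all $f'\in C_0^\infty(V)$. Fix $y\in D$ and a family as in Lemma \ref{lemjet} for $P^{(1)}$, with $f=0$. Put $U^{(i)}(x,\eps)=u^{(i)}_{\sum\eps_jf_j}(x)$. Then
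\[
d_\eps U^{(2)}=\rho\,d_\eps U^{(1)},\qquad\rho(x,\eps)>0,\qquad d_\eps U^{(1)}(y,0)\ne0.
\]
Use $U^{(1)}$ as a coordinate in place of one of the $\eps_j$. Then $U^{(2)}$ is independent of the other $\eps_j$. Thus $U^{(2)}=\Theta(x,U^{(1)})$ near $(y,0)$, where $\Theta$ is smooth, $\Theta(x,0)=0$ and $\Theta_z>0$.

Enlarging the family does not change the germ of $\Theta$ at $(y,0)$, so the germ is independent of the family. These germs therefore define $\Theta$ near $D\times\{0\}$. Over $V$ we have $\Theta=z$, because $U^{(1)}=U^{(2)}$ there.

The operators $P^{(1)}$ and $u\mapsto\Theta_z^{-1}P^{(2)}(\Theta(x,u))$ both have the form \eqref{eqP} with metric $g$. Both annihilate $U^{(1)}(\cdot,\eps)$ near $y$. The jets of these functions fill a neighborhood of $(y,0,0)$, so the two nonlinearities agree there. This is \eqref{eqgauge}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quad}]
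If $w=\nu(z)g^{-1}$, a solution of $\Theta''=\nu\Theta'$ linearizes $P$. Conversely, suppose $P$ is linearizable at $(x_0,0,0)$. By \eqref{eqtrans}, $w=\nu(x,z)g^{-1}$ with $\nu=\p_z\log\Theta_z$, and $\tilde F_p=-2d_x\log\Theta_z$. The latter is independent of $z$, so $d_x\nu=0$. This proves the first assertion.

Identify the diamonds by $\Psi$, write $g=g^{(1)}$, and let $\Xi(x,\cdot)$ be the inverse of $\Theta(x,\cdot)$. Then \eqref{eqgauge} reads
\[
P^{(1)}(\Xi(x,u))=\Xi_z\Big(\square_gu+\tfrac{n-2}2\ip{d\log\lambda}{du}+\lambda w^{(2)}(du,du)\Big).
\]
Comparing the terms of degree $0$, $1$ and $2$ in $du$ gives
\begin{gather}
\square_g\Xi+w^{(1)}(x,\Xi)(d_x\Xi,d_x\Xi)=0,\label{q0}\\
d_x\log\Xi_z+w^{(1)}(x,\Xi)\,d_x\Xi=\tfrac{n-2}4\,d\log\lambda,\label{q1}\\
\Xi_{zz}\,g^{-1}+\Xi_z^2\,w^{(1)}(x,\Xi)=\lambda\,\Xi_z\,w^{(2)}(x,z).\label{q2}
\end{gather}
Set $\psi=\Xi_z(x,0)$, which equals $1$ on $V$. At $z=0$, \eqref{q1} gives $\lambda=\psi^{4/(n-2)}$. Differentiating \eqref{q0} and \eqref{q1} in $z$ at $z=0$ gives
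\begin{equation}\label{eqpsi}
\square_g\psi=0,\qquad d\big(w^{(1)}(x,0)\,d\psi\big)=0.
\end{equation}

If $\psi\equiv1$, then \eqref{q1} becomes $\p_z(d_x\Xi)=-\Xi_zw^{(1)}d_x\Xi$. This is a linear equation in $z$ with zero initial value. So $d_x\Xi=0$ near $z=0$, and $\Xi=z$ because $D$ is connected. By \eqref{q2}, $w^{(1)}=w^{(2)}$ near $z=0$. We now check that $\psi\equiv1$ in the four cases.

(1) Let $W=w^{(1)}(x,0)$. The principal symbols of \eqref{eqpsi} are $\ip\xi\xi$ and the components of $\xi\wedge W\xi$. A common nonzero complex root would be an eigenvector of $W$ with $\ip\xi\xi=0$. As $W$ is self-adjoint with simple spectrum, this vector would be orthogonal to a basis of eigenvectors, which is impossible. By the Nullstellensatz, at a given point all monomials of some degree $k$ lie in the ideal generated by the symbols. This is a surjectivity condition, so it holds nearby with smooth coefficients. Differentiating \eqref{eqpsi}, we can thus express all derivatives of $\psi-1$ of order $k$ linearly through those of lower order. By uniqueness for ordinary differential equations, the set where $\psi-1$ vanishes to infinite order is open. It is also closed and nonempty, so it is $D$.

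(2) Here \eqref{eqpsi} gives $d\psi=\ell\,d\nu$ for a smooth function $\ell$. Then $d\ell\wedge d\nu=0$ and $\ip{d\ell}{d\nu}+\ell\,\square_g\nu=0$. Hence $d\ell=-\ell\,(\square_g\nu)\ip{d\nu}{d\nu}^{-1}d\nu$. Since $\ell=0$ on $V$, it vanishes on $D$.

(3) By the transformation law of the Ricci tensor, the Hessian of $\lambda^{-1/2}$ is a multiple of $g$. So $\lambda^{-1/2}$ is affine along light-like geodesics. It equals $1$ on $V$, and every point of $D$ is reached by such a geodesic from $V$.

(4) Evaluate \eqref{q2} on light-like covectors and take the coefficient of $z^k$. After lowering the indices of each form with its own metric, we get $\cM^{(2)}=\lambda\psi^{k+1}\cM^{(1)}$ on light-like vectors. Hence $\psi^{k+1+4/(n-2)}=1$.
\end{proof}

\section{Examples of non-uniqueness}\label{seccounter}
The first example uses a plane wave metric. The explicit solvability of the wave equation on such metrics is classical \cite{Fr,Wa}. We choose a plane wave that has no effect on the waves that have crossed it, and an observer whose signals cross it but who never meets it.

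\begin{proof}[Proof of Theorem \ref{counter}]
We work first on $\R_t\times(\R/4\mathbb Z)_s\times\R^{n-2}_y$. For a smooth function $H(s)>0$, let
\[
g_H=-dt^2+(ds-dt)^2+H(s)^{-1}dy_1^2+dy_2^2+\dots+dy_{n-2}^2 .
\]
These metrics are globally hyperbolic, with Cauchy hypersurfaces $\{t=\mathrm{const}\}$. Let $g^{(1)}=g_1$ be the flat metric with $H=1$. Its wave operator is $\square_{g_1}=-\p_t^2-2\p_t\p_s+\Delta_y$. Take
\[
\mu(t)=(t,\,2+t/10,\,0),\quad0\le t\le10,\qquad V=\{-1<t<11,\ \tfrac32<s<\tfrac72,\ |y|<1\}.
\]
The curve $(t,2+t/2,0)$ is time-like for every $g_H$, has the same endpoints as $\mu$, and winds around the circle. So every value of $s$ occurs in the diamond. Fix a nonzero $k\ge0$ in $C_0^\infty((0,1))$ with $|k'|<\frac12$, regarded as a function of $s$.

(1) Let $H=1+k'$ and $g^{(2)}=g_H$. Since $|\det g_H|^{1/2}=H^{-1/2}$, a direct computation gives
\[
H^{-1/4}\,\square_{g_H}H^{1/4}=\square_{g_1}+k'(s)\,\p_{y_1}^2 .
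\]
Take the Laplace transform in $t$ and the Fourier transform in $y$, with dual variables $\tau$ and $\eta$. Let $T$ be the operator with multiplier
\[
\exp\Big(-\frac{k(s)\,\eta_1^2}{2\tau}\Big).
\]
Because $k\ge0$, the multiplier is holomorphic and bounded for $\operatorname{Re}\tau>0$. Its $s$-derivatives are polynomially bounded for $\operatorname{Re}\tau\ge1$. By the Paley--Wiener theorem, $T$ maps compactly supported smooth functions to smooth functions and is causal in $t$. Using a cutoff at later times, we can therefore apply $T$ on $\{t<11\}$ to any solution of \eqref{eqsource}. Differentiating the multiplier in $s$ gives $(\square_{g_1}+k'\p_{y_1}^2)T=T\square_{g_1}$. Hence
\begin{equation}\label{eqintertwine}
\square_{g_H}H^{1/4}T=H^{1/4}T\,\square_{g_1},\qquad H^{1/4}T=\mathrm{id}\ \text{ for }s\notin\supp k .
\end{equation}

Let $F$ vanish over a slab $\{s\in J\}$, where $J\subset(0,1)$ is an open interval containing $\supp k$. Let $u^{(1)}$ solve \eqref{eqsource} for $g^{(1)}$, and put $u^{(2)}=H^{1/4}Tu^{(1)}$. For $s\notin\supp k$, the two functions and the two metrics agree. For $s\in J$ we have $\square_{g_1}u^{(1)}=0$. Since $T$ acts separately for each $s$, \eqref{eqintertwine} gives $\square_{g_H}u^{(2)}=0$ there. Thus $u^{(2)}$ solves the second equation with the same source, and it vanishes for $t<-1$. By uniqueness it is the solution of \eqref{eqsource} on $\{t<11\}$. So $L^{(1)}=L^{(2)}$. For $F^{(i)}=\ip{du}{du}_{g^{(i)}}$ and small $f$, the same argument applies to
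\[
u^{(2)}=\log\big(1+H^{1/4}T(e^{u^{(1)}}-1)\big).
\]

With $\mathsf e=H^{-1/2}$, we have locally
\[
g_H=-2\,ds\,d(t-s/2)+\mathsf e(s)^2dy_1^2+dy_2^2+\dots+dy_{n-2}^2 .
\]
Up to symmetries and sign, the only curvature component of this metric is $R_{s1s1}=\mathsf e\,\mathsf e''$. So the Weyl tensor has the component $\mathrm{Weyl}_{s2s2}=\pm\mathsf e''/((n-2)\mathsf e)$. As $\mathsf e$ is periodic and not constant, this is nonzero at some point of $D^{(2)}$.

(2) Let $\psi=1+k(s)$, so that $\square_{g_1}\psi=0$. Put $g^{(2)}=\psi^{4/(n-2)}g_1$ and $\varkappa=\frac{n+2}{n-2}$, and let
\[
F^{(1)}=u^2(\p_{y_1}u)^2,\qquad F^{(2)}=\psi^{4-\varkappa}u^2(\p_{y_1}u)^2.
\]
Both nonlinearities satisfy \eqref{condA}. We have $P^{(2)}(u/\psi)=\psi^{-\varkappa}P^{(1)}u$ and $\psi=1$ on $V$, so $L^{(1)}=L^{(2)}$. With $\chi=\psi^{-2/(n-2)}$, the Ricci tensor of $g^{(2)}$ is $(n-2)\chi^{-1}\chi''\,ds^2$. It is nonzero at some point of $D^{(2)}$.

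Finally, we move the examples to $\R^n$. The set $J^+(V)\cap\{t<11\}$ lies in $\{|y|<30\}$ for all these metrics. Embed $(\R/4\mathbb Z)\times\{|y|\le31\}$ in $\R^{n-1}$ as a solid torus. Each $g_H$ has the form $-dt^2+\mathsf h(dx-X\,dt,dx-X\,dt)$, with a Riemannian metric $\mathsf h$ and a vector field $X$ on this torus. Extend $\mathsf h$ to be Euclidean, $X$ to be zero, and the conformal factor to be $1$ outside a compact set, and extend the nonlinearities smoothly. The resulting metrics on $\R^n$ are globally hyperbolic. By finite speed of propagation, the diamonds and the source-to-solution maps are unchanged.
\end{proof}

\end{document}
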